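# Nuttall's Riemann surface exists: Hermite–Padé asymptotics for arbitrary multivalued functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Stahl's theorem on Padé approximants to Hermite–Padé approximants of both types. The number of functions, the position and nature of their branch points, and the positive ray of multi-indices are arbitrary. We prove that the zeros have a limit distribution, and we find the $n$-th root asymptotics and the exact rate of convergence. When there are finitely many singular points, the limits are governed by an abelian integral on a compact $(m+1)$-sheeted Riemann surface. This proves Nuttall's 1984 conjecture in its $n$-th root form. For algebraic functions we also obtain a functional Roth–Schmidt theorem with error $O(\log^2 n)$.

## 1. Introduction

Kuijlaars, Van Assche and Wielonsky [KVW] described the quadratic Hermite–Padé polynomials of the exponential function by means of a three-sheeted Riemann surface, which they read off from explicit integrals. They single out the paper of Nuttall [Nu], which predicts such a surface for general functions. We construct this surface for multivalued functions and prove that it governs the asymptotics.

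### 1.1 Setting

Fix $m\ge1$ and put $r=m+1$. Let $A\subset\mathbb C$ be a compact set of logarithmic capacity zero, for example a finite set, and let $\Omega=\mathbb C\setminus A$. Let $f=(f_0,\dots,f_m)^T$, with $f_0=1$, be a column of germs at $\infty$ that continue meromorphically along every path in $\widehat{\mathbb C}\setminus A$. We assume throughout:

**(N)** $f_0,\dots,f_m$ are linearly independent over the single-valued meromorphic functions on $\widehat{\mathbb C}\setminus A$.

For $m=1$ this says that $f_1$ is multivalued. For algebraic functions, and for solutions of Fuchsian equations, it is just linear independence over $\mathbb C(z)$ (Lemma 2.2).

Write $\deg=-\operatorname{ord}_\infty$. Fix $\theta_1,\dots,\theta_m>0$ and put $\theta_0=-(\theta_1+\dots+\theta_m)$. A *type I sequence* consists of nonzero polynomial rows $Q_n=(Q_{n,0},\dots,Q_{n,m})$ with
$$\deg (Q_nf)\le n\theta_0+o(n),\qquad \deg Q_{n,j}\le n\theta_j+o(n)\quad(1\le j\le m).\tag{1.1}$$
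A *type II sequence* consists of nonzero polynomial columns $P_n=(P_{n,0},\dots,P_{n,m})^T$ with
$$\deg P_{n,0}\le -n\theta_0+o(n),\qquad \deg (P_{n,j}-f_jP_{n,0})\le -n\theta_j+o(n)\quad(1\le j\le m).\tag{1.2}$$
Such sequences exist by linear algebra. They include every choice of Hermite–Padé polynomials with multi-indices $n_j=n\theta_j+o(n)$, normal or not. The diagonal case is $\theta_1=\dots=\theta_m=1$.

### 1.2 Previous results

For finite $A$ and diagonal indices, Nuttall's conjecture says that the limit zero distribution exists and that its Cauchy transform is an algebraic function of degree $m+1$, whose integral has imaginary periods. See [Nu], and [ATV, §1], where the construction of the surface is listed as unsolved. The main known cases are these.

- For $m=1$ there is Stahl's theorem [St]. An error in the first step of its proof was recently repaired by Komlov [K2].
- Systems of Markov functions on the real line are treated by vector equilibrium problems [GR, GRS].
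- For $m=2$ there are results for two functions with two branch points each, in genus zero [AKV], and for special complex Nikishin systems [RS, Su].
- If the $f_j$ are meromorphic on a given surface with exactly $m+1$ sheets, there is no surface to construct. The asymptotics in that case are due to Nuttall, to Komlov, Palvelev, Suetin and Chirka [KPSC], and to Komlov [K1].

Martínez-Finkelshtein, Rakhmanov and Suetin [MRS, §1] call the general problem "completely open, and even a reasonable approach to its solution is not clear".

### 1.3 New results

Let $\|\cdot\|$ be the maximum norm on $\mathbb C^r$.

**Theorem 1.** *There are continuous functions $\lambda_1\le\dots\le\lambda_r$ on $\Omega$, depending only on $f$ and $\theta$, with sum zero and distinct almost everywhere, such that the following hold for all type I and type II sequences, after $Q_n$ and $P_n$ are multiplied by suitable constants.*

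*(a) $\frac1n\log\|Q_n\|\to\lambda_r$ and $\frac1n\log\|P_n\|\to-\lambda_1$ in $L^1_{\rm loc}(\mathbb C)$.*

*(b) For each $j$, the measures $\frac1n\sum_{Q_{n,j}(\zeta)=0}\delta_\zeta$ and $\frac1n\sum_{P_{n,j}(\zeta)=0}\delta_\zeta$ converge weakly, with no loss of mass at infinity. The limits depend only on $f$, $\theta$ and $j$.*

*(c) The maps $[P_n]:\mathbb C\to\mathbb P^m$ converge in capacity on compact subsets of $\{\lambda_1<\lambda_2\}$ to a holomorphic map. So do the maps $[Q_n]$ on $\{\lambda_m<\lambda_r\}$.*

*(d) One component $D$ of $\{\lambda_1<\lambda_2\}$ contains a punctured neighbourhood of $\infty$. The germ $f$ extends to $D$ as a single-valued meromorphic function, and $P_{n,j}/P_{n,0}\to f_j$ in capacity on compact subsets of $D$. In $L^1_{\rm loc}(D)$,*
$$\tfrac1n\log|Q_nf|\to\lambda_1,\qquad \tfrac1n\log|P_{n,0}|\to-\lambda_1,\qquad \tfrac1n\log\max_j\Big|f_j-\frac{P_{n,j}}{P_{n,0}}\Big|\to\lambda_1-\lambda_2 .$$

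Theorem 4 below says more. In particular it gives the asymptotics of the remainder $Q_nf$ on every sheet of $f$.

**Theorem 2 (Nuttall's surface).** *Let $A$ be finite and $\Pi(z)=\prod_{a\in A}(z-a)$. There is an irreducible equation*
$$w^r+\sum_{k=2}^r\frac{p_k(z)}{\Pi(z)^{k-1}}\,w^{r-k}=0,\qquad p_k\in\mathbb C[z],\tag{1.3}$$
*whose compact Riemann surface $\mathfrak R$ has the following properties.*

*(a) The differential $w\,dz$ is holomorphic over $\mathbb C$ and has imaginary periods. The branches of $w$ at infinity are $(\theta_j+o(1))/z$, $0\le j\le m$.*

*(b) The numbers $\lambda_i(z)$ are the values over $z$ of $g=\operatorname{Re}\int w\,dz$, for a suitable constant of integration.*

*(c) The set $\Sigma=A\cup\bigcup_i\{\lambda_i=\lambda_{i+1}\}$ is a finite union of analytic arcs and points. It carries all the limit measures of Theorem 1(b). Off $\Sigma$, their Cauchy transforms are locally branches of $w$ for type I and of $-w$ for type II.*

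**Theorem 3.** *Let the $f_j$ be algebraic and $A$ finite.*

*(a) There is a constant $C$ such that every nonzero polynomial row $Q$ of degree at most $n$, where $n\ge2$, satisfies*
$$\operatorname{ord}_\infty(Q_0+Q_1f_1+\dots+Q_mf_m)\le mn+C\log^2n .$$

*(b) If the terms $o(n)$ in (1.1) and (1.2) are $O(1)$, then each compact set disjoint from $\Sigma$ contains only $O(\log^2n)$ zeros of $Q_{n,j}$ and of $P_{n,j}$.*

The functional Roth and Schmidt theorems [Rat, Os, Wa] give (a) with error $\varepsilon n+C_\varepsilon$. For $m=1$, the Gonchar–Chudnovsky conjecture asks for $O(1)$. Aptekarev and Yattselev [AY] proved that for branch points in general position.

We do not prove the $O(1)$ bound, or the strong (Szegő-type) asymptotics that Nuttall also conjectured. Single-valued systems such as the exponentials are excluded by (N).

### 1.4 Method

At each point $z$, the growth rates of the expressions $Q_n(z)v(z)$, where $v$ runs over combinations of branches of $f$, should define a filtration of an $r$-dimensional vector space. We construct the expected filtration as a harmonic map into the space of filtrations. We then show that this map is locally diagonal outside a countable set. A maximum principle forces every Hermite–Padé sequence to follow it.

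Harmonic maps into buildings were introduced by Gromov and Schoen [GS]. Their relation to quadratic differentials and spectral curves appears in [Wo, KNPS]. Deducing existence from an irreducibility hypothesis follows the pattern of [Cor]. Comparison with an abelian integral by a maximum principle is used in [KPSC]. Our Theorem 3.1 is a planar relative of the regularity theorems in [GS, BDM], and we prove it directly. We use standard facts on subharmonic functions from [Ran] and [Hö, §3.2].

## 2. Filtrations and the main theorem

### 2.1 Filtrations

Let $V$ be an $r$-dimensional vector space over a field $K$. A *filtration* is a function $\alpha:V\to\mathbb R\cup\{-\infty\}$, equal to $-\infty$ exactly at $0$, such that
$$\alpha(cv)=\alpha(v)\quad(c\in K^\times),\qquad \alpha(v+v')\le\max(\alpha(v),\alpha(v')).$$
A basis $(v_i)$ *splits* $\alpha$ if $\alpha(\sum c_iv_i)=\max\{\alpha(v_i):c_i\ne0\}$. The numbers $\alpha(v_i)$, in increasing order, are the *weights* $\lambda(\alpha)=(\lambda_1,\dots,\lambda_r)$. Put $\sigma_k=\lambda_1+\dots+\lambda_k$.

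If $\lambda_k<\lambda_{k+1}$, we say that $\alpha$ has a *gap* at $k$. Then $F_k(\alpha)=\{\alpha\le\lambda_k\}$ is a $k$-dimensional subspace. These subspaces form the *flag* of $\alpha$. A basis splits $\alpha$ exactly when it is adapted to this flag.

We use the following standard facts; see [Co] and [BH, II.3 and II.10]. Any two flags have a common adapted basis. If $(v_i)$ splits both $\alpha$ and $\alpha'$, then
$$d(\alpha,\alpha')^2=\sum(\alpha(v_i)-\alpha'(v_i))^2,\qquad \langle\alpha,\alpha'\rangle=\sum\alpha(v_i)\alpha'(v_i)$$
do not depend on the basis. With the metric $d$, the set $\mathcal B=\mathcal B(V)$ of filtrations is a complete CAT(0) space. It is the product of a line and $\mathcal B_0=\{\sigma_r=0\}$, the Euclidean cone over the spherical building of $V$.

Put $|\alpha|=|\lambda(\alpha)|$, the Euclidean norm. Then
$$d(\alpha,t\alpha')^2=|\alpha|^2-2t\langle\alpha,\alpha'\rangle+t^2|\alpha'|^2\qquad(t\ge0).\tag{2.1}$$
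Letting $t\to\infty$ shows that $-\langle\cdot,\alpha'\rangle$ is convex and $|\alpha'|$-Lipschitz. The next facts are immediate in a common splitting basis.

**(F1)** The maps $\alpha\mapsto\lambda(\alpha)$ and $\alpha\mapsto\alpha(v)$, for $v\neq0$, are $1$-Lipschitz. The value $\alpha(v)$ is always a weight.

**(F2)** If $d(\alpha,\alpha')$ is less than half the gap of $\alpha$ at $k$, then $\alpha'$ has a gap at $k$ and $F_k(\alpha')=F_k(\alpha)$. If this holds for every gap of $\alpha$, then $d(\alpha,\alpha')=|\lambda(\alpha)-\lambda(\alpha')|$.

**(F3)** If $\alpha$ has a gap at $k$ and $W=F_k(\alpha)$, then restriction and passage to the quotient identify a small ball around $\alpha$ isometrically with a ball in $\mathcal B(W)\times\mathcal B(V/W)$.

The *dual* filtration on $V^*$ is $\alpha^*(v^*)=\max\{-\alpha(v):v^*v\ne0\}$. If $(v_i)$ splits $\alpha$, then the dual basis splits $\alpha^*$, with values $-\alpha(v_i)$. So duality is an isometry.

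### 2.2 Harmonic maps

Korevaar and Schoen [KS] define $W^{1,2}_{\rm loc}$ maps $h$ from a plane domain to a complete CAT(0) space, and their energy density $|\nabla h|^2$. A map is *harmonic* if it locally minimizes energy. We need the following from [KS, Chapter 1 and §§2.2, 2.4].

**(H1)** Energy is lower semicontinuous under $L^2_{\rm loc}$ convergence and additive for product targets. Composition with an $L$-Lipschitz map multiplies the density by at most $L^2$.

**(H2)** If $k$ is the pointwise midpoint of $h$ and $h'$, then
$$|\nabla k|^2\le\tfrac12|\nabla h|^2+\tfrac12|\nabla h'|^2-\tfrac14|\nabla d(h,h')|^2.$$

**(H3)** Harmonic maps are locally Lipschitz. If $h$ and $h'$ are harmonic, then $d(h,h')^2$ is subharmonic.

By (H1), the factors of a harmonic map into a product are harmonic. Also, harmonicity is unchanged if the target is replaced by a closed convex subset containing the image, since nearest-point projection is $1$-Lipschitz.

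For a map $z\mapsto h_z$ into $\mathcal B$ we regard $h(v)$, $\lambda_i$ and $\sigma_k$ as functions of $z$.

**Lemma 2.1.** *Let $h$ be a harmonic map into $\mathcal B$.*

*(a) Each $h(v)$, $v\neq0$, is subharmonic, and $\sigma_r$ is harmonic. Each $\sigma_k$ is superharmonic, and is harmonic where there is a gap at $k$.*

*(b) The function $\mathcal E=\sum|\nabla\lambda_i|^2$ agrees a.e. with a subharmonic function. The Lipschitz constant of $h$ on a disc is at most $\sup\sqrt{\mathcal E}$. On $B(z,\rho/2)$ it is at most $C\rho^{-1}(\int_{B(z,\rho)}|\nabla h|^2)^{1/2}$.*

*Proof.* (a) By (H3) and (2.1), $-\langle h,\alpha'\rangle$ is subharmonic for every $\alpha'$. Take $\alpha'=-1$ on the nonzero vectors of a subspace $W$ and $\alpha'=0$ off $W$. Call the resulting subharmonic function $d_W$. Then
$$h(v)=d_{Kv},\qquad \sigma_r-\sigma_k=\max_{\dim W=r-k}d_W .$$
The constant filtrations $\alpha'=\pm1$ show that $\sigma_r$ is harmonic. Hence $\sigma_k$ is superharmonic. Near a point with a gap at $k$, the space $F_k$ is constant, so $\sigma_k=d_{F_k}$ is also subharmonic.

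(b) By (F2), for each $z$ we have $d(h_z,h_{z'})=|\lambda(z)-\lambda(z')|$ for all $z'$ near $z$. So $h$ and $\lambda$ have the same Lipschitz constant on a disc. Also, $\mathcal E$ is the a.e. limit as $t\to0$ of the locally uniformly bounded subharmonic functions
$$t^{-2}\big(d(h_{z+t},h_z)^2+d(h_{z+it},h_z)^2\big).$$
The last assertion follows from the mean value inequality and $\mathcal E\le|\nabla h|^2$. ∎

### 2.3 The main theorem

After rescaling, assume $A\subset\{|z|<1/2\}$. Let $\widetilde X$ be the universal cover of $\widehat{\mathbb C}\setminus A$, with deck group $\Gamma$. Let $\widetilde\Omega\subset\widetilde X$ be the preimage of $\Omega$; it is connected. Fix a point over $\infty$, and identify $\{1/2\le|z|\le\infty\}$ with its lift through that point. The $f_j$ are then meromorphic functions on $\widetilde X$.

Let $K$ be the field generated over $\mathbb C(z)$ by all branches $f_j\circ\gamma$. Let $V=K^r$, with standard basis $e_0,\dots,e_m$. The group $\Gamma$ acts semilinearly on $V$ by $\gamma v=v\circ\gamma^{-1}$, and hence by isometries on $\mathcal B(V)$.

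**Lemma 2.2.** *Condition (N) holds if and only if the vectors $\gamma f$ span $V$. If $A$ is finite and the $f_j$ solve Fuchsian equations, this is equivalent to linear independence over $\mathbb C(z)$.*

*Proof.* A relation with single-valued coefficients holds for all branches, so it makes every determinant of $r$ branches vanish. Conversely, the annihilator of the $\gamma f$ is $\Gamma$-invariant. Its reduced echelon basis is therefore fixed by $\Gamma$, that is, single-valued.

The entries of this basis are quotients of polynomials in the branches. In the Fuchsian case, near $a\in A$, numerator and denominator are finite sums of terms $(z-a)^\kappa\log^k(z-a)$ with meromorphic coefficients, the exponents $\kappa$ being distinct mod $\mathbb Z$. Comparing coefficients shows that a single-valued quotient is meromorphic at $a$. So the entries are rational. ∎

Put $b_0=f$ and $b_j=e_j$ for $1\le j\le m$. The dual basis is $b_0^*=e_0^*$, $b_j^*=e_j^*-f_je_0^*$. Conditions (1.1) and (1.2) become
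$$\deg(Q_nb_j)\le n\theta_j+o(n),\qquad \deg(b_j^*P_n)\le-n\theta_j+o(n)\qquad(0\le j\le m).\tag{2.2}$$
Let $\xi\in\mathcal B_0$ be the filtration split by $(b_j)$ with $\xi(b_j)=\theta_j$.

A map $h:\widetilde\Omega\to\mathcal B_0$ is *equivariant* if $h_{\gamma x}(\gamma v)=h_x(v)$. Its weights and its energy density are then functions on $\Omega$.

**Theorem 4.** *There is a unique equivariant harmonic map $h:\widetilde\Omega\to\mathcal B_0$ such that*
$$|h|\text{ is bounded on bounded subsets of }\Omega,\qquad d(h_z,(\log|z|)\,\xi)=O(1)\quad(z\to\infty).\tag{2.3}$$
*Every type I sequence and every type II sequence can be normalized so that, for all nonzero $v\in V$ and $v^*\in V^*$,*
$$\tfrac1n\log|Q_nv|\to h(v),\qquad \tfrac1n\log|v^*P_n|\to h^*(v^*)\qquad\text{in }L^1_{\rm loc}(\widetilde\Omega).\tag{2.4}$$

The functions $\lambda_i$ of Theorem 1 are the weights of this map.

## 3. Local structure of harmonic maps

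In this section $K$ is any field. We say that $h$ is *split* on an open set if a single basis $(v_i)$ splits $h_z$ at all its points and the functions $\phi_i=h(v_i)$ are harmonic there.

**Theorem 3.1.** *Let $h$ be a harmonic map from a plane domain to $\mathcal B(V)$, and put $a_i=2\partial\lambda_i$.*

*(a) The coefficients of $\prod_i(w-a_i)$ agree a.e. with holomorphic functions.*

*(b) Outside a closed countable set, $h$ is locally split.*

*Proof.* Let $\mu=-\sum_k\Delta\sigma_k$. This is a positive measure, and $|\Delta\lambda_i|\le\mu$. Mollifying $\lambda_i$ and using the chain rule shows that $\nu_{i,p}=\bar\partial(a_i^p)$ is a measure, with
$$|\nu_{i,p}|\le pL^{p-1}\mu\quad\text{on any open set where }|a_i|\le L.\tag{3.1}$$

**Step 1: conservation laws.** We prove by induction on $r$ that
$$\sum_i\lambda_i^q\,\nu_{i,p}=0\qquad\text{for all integers }p,q\ge0.\tag{3.2}$$
For $r=1$ this holds because $\lambda_1$ is harmonic. Let $r>1$ and $Z=\{\lambda_1=\lambda_r\}$. Near a point outside $Z$, (F3) writes $h$ as a pair of harmonic maps of lower rank. So (3.2) holds off $Z$.

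On $Z$ all weights are equal. It therefore suffices to show that each $s_p=\sum a_i^p$ is holomorphic. This assertion is unchanged if we subtract the harmonic function $\sigma_r/r$ from $h$. So assume $\sigma_r=0$ and $p\ge2$. Then $Z=\{\lambda=0\}$.

The measure $\sum\lambda_i\Delta\lambda_i$ vanishes off $Z$ by induction, and on $Z$ trivially. Hence
$$\Delta|\lambda|^2=2\mathcal E.\tag{3.3}$$
By (3.1), $\bar\partial s_p=\kappa\mu$, where $\kappa$ is locally bounded and vanishes off $Z$. By the Besicovitch differentiation theorem, it suffices to prove $\kappa(z_0)=0$ when $z_0\in Z\cap\operatorname{supp}\mu$ is a Lebesgue point of $\kappa$ with respect to $\mu$.

Take $z_0=0$, and let $c=\mathcal E(0)$ be the value of the subharmonic representative. If $c=0$, upper semicontinuity allows us to take $L$ arbitrarily small in (3.1) near $0$. Then $\kappa(0)=0$.

Suppose $c>0$, and consider the harmonic maps $h^\rho_z=\rho^{-1}h_{\rho z}$. Along a sequence $\rho\to0$, their weights converge locally uniformly to a Lipschitz map $\ell:\mathbb C\to\mathbb R^r$ with $\ell(0)=0$. The partial sums of the weights are superharmonic, so their Laplacians have locally bounded mass. Integration by parts then shows that the gradients converge in $L^2_{\rm loc}$. Since the gradients are bounded,
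$$s_p(\rho\,\cdot)\to s:=\sum(2\partial\ell_i)^p\quad\text{in }L^1_{\rm loc}.$$
Upper semicontinuity and the mean value inequality give $\mathcal E(\rho\,\cdot)\to c$ in $L^1_{\rm loc}$. With (3.3) we obtain
$$|\nabla\ell|^2=c,\qquad \Delta|\ell|^2=2c.$$
Since $|\ell|^2\le C|z|^2$, Liouville's theorem shows that $|\ell|^2$ is a nonzero quadratic form.

*We claim that $s$ is constant.* It is holomorphic where $\ell\ne0$, because $s_p$ is holomorphic off $Z$. If $\ell$ vanishes only at $0$, the claim follows because $s$ is bounded.

Otherwise, after a rotation, $|\ell|^2=cx^2$ with $x=\operatorname{Re}z$. Then $|\nabla\ell|^2=|\nabla|\ell||^2$, so $\ell/|x|$ is constant on each of the half-planes $x>0$ and $x<0$.

Choose a basis $(v_i^\rho)$ splitting both $h^\rho_1$ and $h^\rho_{-1}$. Along a subsequence, the functions $h^\rho(v_i^\rho)$ converge locally uniformly to subharmonic functions $u_i$. At each point $u_i$ equals one of the $\ell_j$. By continuity,
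$$u_i=t_ix\quad(x>0),\qquad u_i=t_i'|x|\quad(x<0),$$
where $(t_i)$ and $(t_i')$ are permutations of $\ell(1)$ and $\ell(-1)$. Subharmonicity gives $t_i+t_i'\ge0$. But $\sum t_i=\sum t_i'=0$, so $t_i'=-t_i$. Thus $s=\sum t_i^p$ on both half-planes, which proves the claim.

The measures $\mu^\rho$ associated with $h^\rho$ converge to $\mu^0=\Delta u$, where $u=-\sum_k(\ell_1+\dots+\ell_k)$. We have $u\ge0$, $u(0)=0$ and $u\not\equiv0$. Hence $\mu^0\ne0$. For every test function $\eta$, the Lebesgue point property gives
$$\kappa(0)\int\eta\,d\mu^0=\lim\int\eta(z)\kappa(\rho z)\,d\mu^\rho(z)=-\int s\,\bar\partial\eta=0 .$$
So $\kappa(0)=0$. This proves (3.2), and (a) follows from Newton's identities.

**Step 2: the weights are values of harmonic functions.** Outside a discrete set, the distinct roots of $\prod(w-a_i)$ are locally holomorphic functions $w_j$ that never meet. On a small disc of this kind write $w_j=2\partial\psi_j$ with $\psi_j$ real and harmonic. Let $L_j(z,w)$ be the Lagrange polynomial in $w$ that equals $1$ at $w_j(z)$ and $0$ at the other roots. It is holomorphic in $z$. Consider
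$$H_{j,q}=\sum_i(\lambda_i-\psi_j)^qL_j(z,a_i)=\sum_{i:\,a_i=w_j}(\lambda_i-\psi_j)^q .$$
The product rule for $\bar\partial$ holds for a Lipschitz function times $a_i^p$, as one sees by mollifying the Lipschitz factor. The terms containing the $\nu_{i,p}$ cancel by (3.2). Therefore
$$\bar\partial H_{j,q}=\frac q2\sum_i(\lambda_i-\psi_j)^{q-1}\,\overline{(a_i-w_j)}\,L_j(z,a_i)=0 .$$
Each $H_{j,q}$ is real, hence a.e. constant. So the multiset $\{\lambda_i-\psi_j:a_i=w_j\}$ is a.e. constant.

By continuity, the weights throughout the disc are the values of $r$ harmonic functions of the form $\psi_j+\text{const}$. The difference of any two of these is constant or has no critical point.

**Step 3: splitting.** The zero sets of the nonconstant differences are smooth analytic curves. Apart from a discrete set, each point of the disc has a neighbourhood which their union misses or cuts along a single arc.

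On each of the at most two sides, the flag of $h$ is constant by (F2). Choose a basis $(v_i)$ adapted to both flags. It splits $h$ on both sides, and by continuity on the arc. The functions $h(v_i)$ are subharmonic and their sum $\sigma_r$ is harmonic. So each is harmonic.

The set of points with no split neighbourhood is therefore countable. It is closed by definition. ∎

## 4. Construction of the harmonic map

We return to §2.3. Write $\mathbb D_\rho=\{|z|<\rho\}$ and $G=\{1/2<|z|<1\}$. Constants $C$ and $c>0$ may change from line to line.

For an equivariant $h\in W^{1,2}_{\rm loc}(\widetilde\Omega,\mathcal B_0)$, put $\beta=-\langle h,\xi\rangle$ on $|z|>1/2$. For $\rho\ge1$ define
$$J_\rho(h)=\int_{\mathbb D_\rho\setminus A}|\nabla h|^2+2\int_0^{2\pi}\beta(\rho e^{i\vartheta})\,d\vartheta+2\pi|\xi|^2\log\rho .$$
Let $\beta'$ denote the radial derivative. Then $J_\rho=J_1+\int_{1<|z|<\rho}I$, where
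$$I=|\nabla h|^2+\frac{2\beta'}{|z|}+\frac{|\xi|^2}{|z|^2}.$$
Since $|\beta'|\le|\xi||\nabla h|$,
$$I\ge\Big(|\nabla h|-\frac{|\xi|}{|z|}\Big)^2,\qquad I\ge\frac1{|\xi|^2}\Big(\beta'+\frac{|\xi|^2}{|z|}\Big)^2.\tag{4.1}$$
So $J_\rho$ increases to a limit $J$, which we shall minimize. The map equal to $0$ over $\mathbb D_1$ and to $(\log|z|)\xi$ on $|z|\ge1$, extended equivariantly, has $J=0$.

**Step 1: coercivity.** This is where (N) is used. Suppose that $E=\int_{\mathbb D_1\setminus A}|\nabla h|^2$ is finite. We show that
$$J(h)\ge E+c\,\big\||h|\big\|_{L^2(G)}-C\sqrt E.\tag{4.2}$$
By Lemma 2.2 there are $\gamma_1=1,\gamma_2,\dots,\gamma_r$ such that the $\gamma_if$ form a basis. Let $u=h(f)$, a function on $\widetilde\Omega$. For $z\in G$,
$$\lambda_r(z)=\max_ih_z(\gamma_if)=\max_iu(\gamma_i^{-1}z).$$
The preimage of $\mathbb D_1\setminus A$ is connected, since a path in $\widetilde\Omega$ can be retracted radially into it. Join the annuli $\gamma_i^{-1}G$ inside this preimage by finitely many discs. The Poincaré inequality for $u$ on the resulting connected set shows that $\delta=\lambda_r-h(f)\ge0$ satisfies
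$$\|\delta\|_{L^2(G)}\le C\sqrt E .$$

Fix $z\in G$ and a basis $v_0,\dots,v_m$ splitting $h_z$ and $\xi$, with $\xi(v_j)=\theta_j$. Then $v_0\in Kf$. Since $\sum\theta_j=0$,
$$\beta=\sum_{j=0}^m\theta_j\big(\lambda_r-h(v_j)\big).$$
The brackets are nonnegative, their sum is $r\lambda_r\ge|h|$, and the first is $\delta$. Since $\theta_j>0$ for $j\ge1$, we get $\beta\ge c|h|-C\delta$.

Finally, the mean of $\beta$ on the unit circle differs from its mean on $G$ by at most $C\sqrt E$, and $\||h|\|_{L^2(G)}\le C\int_G|h|+C\sqrt E$. Together with $J\ge J_1$, this gives (4.2).

**Step 2: a minimizer.** By (4.2), $J_*=\inf J$ is finite. By (4.1) and (4.2), the quantity $N(h)=\int_G|h|^2$ and the energy over each $\mathbb D_\rho\setminus A$ are bounded on $\{J\le J_*+1\}$.

If $k$ is the midpoint of $h$ and $h'$, then (H2), convexity of $-\langle\cdot,\xi\rangle$ and the CAT(0) inequality give
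$$J(k)\le\frac{J(h)+J(h')}2-\frac14\int_\Omega|\nabla d(h,h')|^2,\qquad N(k)\le\frac{N(h)+N(h')}2-\frac14\int_Gd(h,h')^2 .$$
Let $\mathcal C_n=\{J\le J_*+1/n\}$ and $N_n=\inf_{\mathcal C_n}N$. The sequence $N_n$ is nondecreasing and bounded. Choose $h^n\in\mathcal C_n$ with $N(h^n)\le N_n+1/n$.

For $l\ge n$ the midpoint of $h^n$ and $h^l$ lies in $\mathcal C_n$. Hence
$$\int_\Omega|\nabla d(h^n,h^l)|^2+\int_Gd(h^n,h^l)^2\to0\qquad(n\to\infty).$$
By the Poincaré inequality, $(h^n)$ is Cauchy in $L^2_{\rm loc}$. Let $h$ be its limit.

The associated functions $\beta$ converge weakly in $W^{1,2}_{\rm loc}$, so their circular means converge. By (H1), $J_\rho(h)\le J_*$ for every $\rho$. Thus $h$ minimizes $J$.

A change of $h$ inside a small disc extends equivariantly, and it changes $J$ by exactly the change in energy. So $h$ is harmonic.

**Step 3: boundedness near $A$.** The function $\lambda_r$ is subharmonic on $\Omega$ and has finite Dirichlet integral on $\mathbb D_1\setminus A$. Take $M>\max_{|z|=1}\lambda_r$ and put $u=\min((\lambda_r-M)^+,1)$ on $\mathbb D_1\setminus A$.

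Since $A$ has capacity zero, there are Lipschitz functions $0\le\eta_n\le1$ that vanish near $A$, tend to $1$ a.e., and satisfy $\int|\nabla\eta_n|^2\to0$. Testing subharmonicity against $\eta_nu$ gives
$$\int\eta_n|\nabla u|^2\le\int|\nabla\lambda_r||\nabla\eta_n|\to0 .$$
So $u$ is constant, and therefore zero. Hence $|h|\le r\lambda_r\le rM$ on $\mathbb D_1\setminus A$.

**Step 4: behaviour at infinity.** Put $t=\log|z|$. We know that $\int_{|z|>1}I<\infty$. By (4.1), the energy on dyadic annuli is bounded. By Lemma 2.1(b), $|h|$ and $\beta$ therefore have bounded oscillation on large circles.

Applying Cauchy–Schwarz and (4.1) to their circular means gives
$$|h|\le|\xi|t+O(\sqrt t),\qquad \beta=-|\xi|^2t+O(\sqrt t).$$
By (2.1), $d(h,t\xi)^2=O(t^{3/2})$. So for large $t$, (F2) shows that $h$ has the gaps of $\xi$, with the same subspaces $F_k$, and that
$$d(h,t\xi)^2=\sum\varepsilon_i^2,\qquad \varepsilon_i=\lambda_i-t\lambda_i(\xi)=o(t).$$

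Each partial sum $\varepsilon_1+\dots+\varepsilon_k$ is superharmonic and $o(\log|z|)$, hence bounded below near $\infty$. At the gaps of $\xi$ it is harmonic, hence bounded. Within a block of equal weights of $\xi$, the $\varepsilon_i$ increase with $i$, the first is bounded below, and their sum is bounded. So all $\varepsilon_i$ are bounded. This proves (2.3).

## 5. The Riemann surface

From now on $h$ is any equivariant harmonic map into $\mathcal B_0$ satisfying (2.3). By Theorem 3.1 it is locally split over $\Omega'=\Omega\setminus S$, where $S$ is countable and closed in $\Omega$. The set $A\cup S$ is closed and polar in $\mathbb C$, so $\Omega'$ is connected.

At each point of $\Omega'$, the germs of the harmonic functions $\phi_i$ are determined by the weights, because real-analytic germs form an integral domain. The distinct germs form a finite covering $\mathfrak R'\to\Omega'$. Evaluation defines a harmonic function $g$ on $\mathfrak R'$.

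**Lemma 5.1.** *The covering $\mathfrak R'$ is connected and has $r$ sheets. In particular the weights are distinct almost everywhere.*

*Proof.* Take a component with $k$ sheets, and let $H$ be the sum of $g$ over its fibres. Then $H$ is harmonic on $\Omega'$ and bounded on bounded sets, so it extends harmonically to $\mathbb C$. It is $O(\log|z|)$, so it is constant.

On the other hand, $H(z)$ is a sum of $k$ of the weights. By (2.3) it equals $(\sum_{j\in I}\theta_j)\log|z|+O(1)$ for a $k$-element set $I$, which may depend on $z$. No nonempty proper subset of $\theta_0,\dots,\theta_m$ has sum zero. Hence $k=r$. ∎

*Proof of Theorem 2(a), (b).* Let $A$ be finite. By Theorem 3.1, the coefficients of $\chi(z,w)=\prod(w-2\partial\lambda_i)$ are holomorphic in $\Omega$. We use the map of §4, which has finite energy near $A$ and bounded energy on dyadic annuli near $\infty$. Lemma 2.1(b) gives
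$$|\nabla\lambda|=o(|z-a|^{-1})\quad(z\to a\in A),\qquad |\nabla\lambda|=O(|z|^{-1})\quad(z\to\infty).$$
Together with $\sum\lambda_i=0$, this shows that $\chi$ has the form (1.3).

Suppose that two distinct germs $\phi_i,\phi_j$ differed by a constant. By Lemma 5.1 we could continue them so that $\phi_i$ becomes $\lambda_1$ at an arbitrarily distant point. This contradicts $\lambda_2-\lambda_1\to\infty$. So the $r$ germs $2\partial\phi_i$ are distinct. They are permuted transitively, so $\chi$ is irreducible. The part of its compact Riemann surface $\mathfrak R$ over $\Omega'$ is $\mathfrak R'$.

The function $g$ is locally bounded over $\mathbb C$, so it extends harmonically there, and $w\,dz=2\partial g$. The periods are imaginary because $g$ is single-valued. Near a point over $\infty$ we have $g=O(\log|z|)$, so $g$ is a multiple of $\log|z|$ plus a function harmonic at that point. By (2.3), these multiples are the $\theta_j$. ∎

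We record the local form of the branches. Near any point of $\widehat{\mathbb C}$, let $\tau$ be a suitable root of a local coordinate. Then each branch of $g$ has the form
$$\phi_i=c_i\log|\tau|+(\text{a function harmonic at }\tau=0),\tag{5.1}$$
with $c_i=0$ at finite points. No two branches are identical. By compactness, $\Sigma$ is a finite union of analytic arcs and points.

## 6. Asymptotics of the polynomials

### Proof of Theorem 4

Existence was proved in §4. Normalize a type I sequence by
$$\max_{\overline G}\tfrac1n\log\|Q_n\|=\max_{\overline G}\lambda_r .\tag{6.1}$$
All components of $Q_n$ have degree $O(n)$. So $\frac1n\log\|Q_n\|$ is locally uniformly bounded above on $\mathbb C$.

On a connected surface, a sequence of subharmonic functions that is locally uniformly bounded above has a subsequence that converges in $L^1_{\rm loc}$ or tends locally uniformly to $-\infty$. To treat all vectors $v$ at once, fix a free ultrafilter on $\mathbb N$ and take limits along it:
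$$u_v=\lim\tfrac1n\log|Q_nv| .$$
Each $u_v$ is subharmonic on $\widetilde\Omega$ or identically $-\infty$. Poles of $v$ do not matter: we can clear them with a holomorphic function $q\not\equiv0$ on $\widetilde\Omega$, and $\frac1n\log|q|\to0$ in $L^1_{\rm loc}$. We have
$$u_{cv}=u_v\ \ (c\in K^\times),\qquad u_{v+v'}\le\max(u_v,u_{v'}),\qquad u_{\gamma v}(\gamma x)=u_v(x).\tag{6.2}$$
These hold a.e., hence everywhere. It suffices to prove $u_v=h(v)$ for every ultrafilter.

**Step 1: a maximum principle.** Define
$$M(x)=\sup_{v\ne0}\big(u_v(x)-h_x(v)\big).$$
By (6.2), $M$ is $\Gamma$-invariant, so it is a function on $\Omega$. On a disc where $h$ is split by $(v_i)$, (6.2) also gives
$$M=\max_i(u_{v_i}-\phi_i).$$
So $M$ is subharmonic on $\Omega'$, or identically $-\infty$. Moreover
$$\max_ju_{e_j}-\lambda_r\le M\le\max_ju_{e_j}-\lambda_1 .$$
Thus $M\not\equiv-\infty$ by (6.1), and $M$ is bounded above on bounded sets.

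Choose $R$ so large that $f$ is holomorphic on $R\le|z|<\infty$. By (2.2) and the maximum principle, $u_{b_j}\le\theta_j\log|z|+C$ there. Hence, uniformly in $v$,
$$u_v\le\xi(v)\log|z|+C\le h(v)+C' .$$
So $M$ is bounded above on all of $\Omega'$. It extends subharmonically across the closed polar set $A\cup S$. By Liouville's theorem it equals a finite constant on $\Omega'$, which we again call $M$.

**Step 2: equality on every sheet.** On a split disc, each function $u_{v_i}-\phi_i-M$ is subharmonic (possibly $-\infty$) and nonpositive. So it is either identically zero or everywhere negative. Call $\phi_i$ *active* in the first case. At least one $\phi_i$ is active.

Let $x$ be a point of the disc where the weights are distinct. We claim:
$$\phi_i\text{ is active}\iff u_v(x)=h_x(v)+M\ \text{ for every }v\text{ with }h_x(v)=\phi_i(x).\tag{6.3}$$
For the implication from right to left, take $v=v_i$. Conversely, any such $v$ equals $cv_i+v'$ with $c\ne0$ and $h_x(v')<\phi_i(x)$. Then $u_{v'}(x)<\phi_i(x)+M$. If $\phi_i$ is active, the inequality $u_{v_i}\le\max(u_v,u_{v'})$ forces $u_v(x)=\phi_i(x)+M$.

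By (6.3) and equivariance, activity does not depend on the basis or on the lift of the disc. So the active germs form a nonempty open and closed subset of $\mathfrak R'$. By Lemma 5.1, all germs are active. By (6.3), $u_v=h(v)+M$ a.e. for every $v\neq0$.

In particular $\frac1n\log\|Q_n\|\to\lambda_r+M$. This limit is continuous, so Hartogs' lemma shows that the maxima over $\overline G$ converge. By (6.1), $M=0$. This proves (2.4) for type I.

For type II, apply the same argument to $V^*$, $h^*$, $b_j^*$ and $-\theta_j$. The dual bases split $h^*$, with harmonic weights $-\phi_i$, so the covering is again $\mathfrak R'$.

Finally, apply (2.4) with one type I sequence to two maps satisfying (2.3). The maps must differ by an additive constant. Both have $\sigma_r=0$, so they are equal. ∎

### Proof of Theorem 1 and Theorem 2(c)

(a), (b). Take $v=e_j$ and $v^*=e_j^*$ in (2.4). The limits are $\Gamma$-invariant. By compactness of subharmonic functions, they extend subharmonically to $\mathbb C$ and the convergence holds in $L^1_{\rm loc}(\mathbb C)$. Taking maxima over $j$ gives (a). Taking Laplacians shows that the zero measures converge to
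$$\tfrac1{2\pi}\Delta h(e_j)\qquad\text{and}\qquad\tfrac1{2\pi}\Delta h^*(e_j^*).$$
By (2.3), these have masses $\xi(e_j)$ and $\xi^*(e_j^*)$. By (2.2), $\deg Q_{n,j}\le n\xi(e_j)+o(n)$ and $\deg P_{n,j}\le n\xi^*(e_j^*)+o(n)$. So no mass is lost.

Off $\Sigma$, the function $h(e_j)$ is locally one of the harmonic functions $\lambda_i$, and $h^*(e_j^*)$ is one of the $-\lambda_i$. A subharmonic function $u$ of logarithmic growth has $2\partial u$ as the Cauchy transform of its Riesz measure. This completes Theorem 2(c).

(c). On a component of the preimage of $\{\lambda_1<\lambda_2\}$, the line $F_1(h)$ is constant. Write it as $Kv$, where some coordinate $v_k$ equals $1$. By equivariance, $[v]$ descends to a holomorphic map into $\mathbb P^m$.

We have $h^*(e_k^*)=-\lambda_1$. The forms $e_j^*-v_je_k^*$ span the annihilator of $v$, so the largest value of $h^*$ on them is $-\lambda_2$. By (2.4),
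$$\tfrac1n\log|P_{n,k}|\to-\lambda_1,\qquad \tfrac1n\log\max_j|P_{n,j}-v_jP_{n,k}|\to-\lambda_2\qquad\text{in }L^1_{\rm loc}.\tag{6.4}$$
By Hartogs' lemma, the second expression is at most $-\lambda_2+o(1)$, locally uniformly away from the poles of $v$.

The first limit is harmonic. So on a small disc the first expression is $-\lambda_1+o(1)$, uniformly, plus the logarithmic potential of a measure whose mass tends to zero. Such potentials tend to zero in capacity. Hence $P_{n,j}/P_{n,k}\to v_j$ in capacity. The dual argument shows that $[Q_n]$ converges to the annihilator of $F_m(h)$.

(d). By (2.3) and (F2), $F_1(h)=Kf$ near $\infty$. So on $D$ we may take $v=f$ and $k=0$, and $f$ descends to $D$. Also $h(f)=\lambda_1$ there. Now (2.4) and (6.4) give the assertions. ∎

## 7. Algebraic functions: proof of Theorem 3

Now $K$ is a finite Galois extension of $\mathbb C(z)$. It is the function field of a compact Riemann surface $Y$, unramified over $\infty$. Elements of $\Gamma$ that fix $K$ act trivially on $\mathcal B$. So $h$ is a single-valued map on the part of $Y$ over $\Omega$.

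**Lemma 7.1.** *Let $y\in Y$, and let $t$ be a local coordinate at $y$.*

*(a) A punctured neighbourhood of $y$ is covered by finitely many open sectors on each of which $h$ is split.*

*(b) On a punctured neighbourhood of $y$ there is a split map $h^y$ with $d(h,h^y)=O(|t|^\varepsilon)$ for some $\varepsilon>0$. If $z(y)\neq\infty$, it is constant. At the distinguished point over $\infty$, its splitting basis satisfies $h^y(v_i)=\xi(v_i)\log|z|+\text{const}$. At the other points over $\infty$ it is a Galois conjugate of this map.*

*Proof.* (a) By (5.1), each direction lies inside a small narrow sector with two properties. Every difference $\phi_i-\phi_j$, $i\ne j$, has at most one zero on each circular arc across the sector, and it has no zero on the two bounding rays. The flag of $h$ is constant along each of these rays. Choose a basis adapted to both flags, and number the $\phi_i$ increasingly on the first ray.

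Follow a circular arc from the first ray to the second, avoiding the countable set over $S$. For a vector $v\neq 0$ and a point where the weights are distinct, let $\iota(v)$ be the index with $h(v)=\phi_{\iota(v)}$.

Locally, $h(v)$ is the maximum of a fixed subfamily of the $\phi_i$. So $\iota(v)$ changes only when another branch overtakes $\phi_{\iota(v)}$. Each pair crosses at most once, so the new index is smaller. Thus $\iota(v)$ never increases.

At both ends of the arc, the indices of our basis vectors are a permutation of $1,\dots,r$. They are therefore constant. After renumbering, $h(v_i)=\phi_i$ on a dense subset of the sector where these values are distinct. So $(v_i)$ splits $h$ there, and by continuity on the whole sector.

(b) If $z(y)\ne\infty$, then (5.1) gives $|\nabla_t\lambda|=O(|t|^{\varepsilon-1})$. By Lemma 2.1(b) and completeness, $h$ converges at $y$ with error $O(|t|^\varepsilon)$.

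At the distinguished point over $\infty$, the flag of $h$ contains that of $\xi$. As in (F3), $h$ is then a tuple of harmonic maps into the filtration spaces of the successive quotients. Subtract the appropriate $\theta_j\log|z|$ from each. By (5.1), the same argument shows that the resulting maps converge with error $O(|t|^\varepsilon)$. Lift splitting bases of their limits to $V$. ∎

### Patching local subharmonic functions

By compactness, finitely many split sectors cover $Y$ minus a finite set $T$. Enlarge $T$ to contain the points over $A\cup\{\infty\}$ and the poles of all the basis matrices and their inverses. Let $\delta$ be the distance to $T$ in a fixed smooth conformal metric. There is $0<c<1/2$ such that every disc $B(x,c\delta(x))$ lies in one of the sectors. Fix one $\varepsilon$ in Lemma 7.1(b) for all $y\in T$.

Let $n$ be a large real number and $k$ a real number. Suppose that a nonzero polynomial row $Q$ satisfies
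$$\deg(Qb_j)\le n\theta_j-k\qquad(0\le j\le m).\tag{7.1}$$
Put $\varrho=n^{-1/\varepsilon}$. Choose $O(\log n)$ discs $B(x,c\delta(x))$ with $\delta(x)\ge\varrho$, such that the concentric discs of half the radius cover $\{\delta\ge\varrho\}$. Add the discs $B(y,2\varrho)$ for $y\in T$. Call all these discs $B_l$.

On a disc of the first kind, use the basis of a sector containing it to define
$$N_l=\max_i\big(\log|Qv_i|-n\,h(v_i)\big).$$
On $B(y,2\varrho)$, use the same formula with $h^y$ and its basis. Each $N_l$ is subharmonic off $T$.

On overlaps we have
$$N_l\le N_{l'}+C\log n.\tag{7.2}$$
Indeed, overlaps lie in $\{\delta\ge\varrho/2\}$. There the coefficients in a change of basis $v_i=\sum c_{ij}v_j'$ are $O(n^C)$. If $(v_j')$ splits $h$, then $c_{ij}\ne0$ implies $h(v_j')\le h(v_i)$. Passing between $h$ and $h^y$ costs only $n\,d(h,h^y)=O(1)$.

Choose smooth functions $0\le\eta_l\le1$, compactly supported in $B_l$ and equal to $1$ on the disc of half the radius, with $\int|\Delta\eta_l|\le C$. Fix $L$ larger than the constant in (7.2), and put
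$$U(x)=\max_{l:\,x\in B_l}\big(N_l(x)+L\eta_l(x)\log n\big).$$
By (7.2), the $l$-th term can be omitted near $\partial B_l$. Hence $\Delta U\ge-\nu$ off $T$, where $\nu=L\log n\sum_l|\Delta\eta_l|$ has mass $O(\log^2n)$.

Near $y\in T$, the function $U-\kappa_y\log|t|$ is subharmonic. Here we may take $\kappa_y=-C$ if $z(y)\ne\infty$, since the basis vectors have poles of bounded order. Over $\infty$ we may take $\kappa_y=k-C$, since (7.1) gives $\deg(Qv_i)\le n\xi(v_i)-k+C$. Thus, on all of $Y$,
$$\Delta U\ge-\nu+2\pi\sum_{y\in T}\kappa_y\delta_y,\tag{7.3}$$
where $\delta_y$ is the Dirac mass. The total mass of $\Delta U$ is zero. Therefore
$$k\le C\log^2n.\tag{7.4}$$

### Proof of (a)

Take $\theta_1=\dots=\theta_m=1$. Suppose $\deg Q\le N$ and $\operatorname{ord}_\infty(Qf)=mN+rk$ with $k>0$. Then (7.1) holds with $n=N+k$. By (7.4), $k\le C\log^2(N+k)$ whenever $N+k$ is large. So $k=O(\log^2N)$. ∎

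### Proof of (b)

Now $Q_n$ satisfies (7.1) with $k=O(1)$. By (7.3), $\Delta U$ has total variation $O(\log^2n)$. Normalize $Q_n$ so that $U$ has mean zero. The Green representation on $Y$ gives $\|U\|_{L^1}=O(\log^2n)$.

On any split disc put
$$w_{n,i}=\frac{\log|Q_nv_i|-n\phi_i}{\log^2n}.$$
Off a finite set these functions are subharmonic. As in (7.2), their maximum differs from $U/\log^2n$ by $o(1)$ there, locally uniformly. So the maximum is bounded in $L^1_{\rm loc}$, and each $w_{n,i}$ is locally uniformly bounded above.

Fix a free ultrafilter, and now call $\phi_i$ active if $w_{n,i}$ does not tend to $-\infty$. At least one branch is active. Near a point with distinct weights and outside a finite set, any $v$ with $h(v)=\phi_i$ satisfies
$$Q_nv=qQ_nv_i+O\big(e^{n\phi_i-c'n}\big)$$
for some $q\in K^\times$ and $c'>0$. So activity does not depend on the basis. By equivariance it does not depend on the lift. By Lemma 5.1, every branch is active.

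Taking $v=e_j$, consider the subharmonic functions
$$\frac{\log|Q_{n,j}|-n\,h(e_j)}{\log^2n}\qquad\text{on }\mathbb C\setminus\Sigma .$$
They are locally uniformly bounded above off a finite set, and hence everywhere by the maximum principle. By what we just proved, no subsequence tends to $-\infty$ on a component. So they are bounded in $L^1_{\rm loc}$, and their Riesz measures are locally bounded. This is the required bound on the zeros of $Q_{n,j}$. The proof for $P_{n,j}$ is the same, with $h^*$ in place of $h$. ∎

## References

[AKV] A. I. Aptekarev, A. B. J. Kuijlaars, W. Van Assche, *Asymptotics of Hermite–Padé rational approximants for two analytic functions with separated pairs of branch points (case of genus 0)*, arXiv:0708.0946.

[ATV] A. I. Aptekarev, D. N. Toulyakov, W. Van Assche, *Hyperelliptic uniformization of algebraic curves of the third order*, arXiv:1411.6788.

[AY] A. I. Aptekarev, M. L. Yattselev, *The Gonchar–Chudnovskies conjecture and a functional analogue of the Thue–Siegel–Roth theorem*, Trans. Moscow Math. Soc. 83 (2022), 251–268.

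[BDM] C. Breiner, B. K. Dees, C. Mese, *Harmonic maps into Euclidean buildings and non-Archimedean superrigidity*, arXiv:2408.02783.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Co] C. Cornut, *Filtrations and buildings*, Mem. Amer. Math. Soc. 266 (2020).

[Cor] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[GR] A. A. Gonchar, E. A. Rakhmanov, *On the convergence of simultaneous Padé approximants for systems of functions of Markov type*, Trudy Mat. Inst. Steklov. 157 (1981).

[GRS] A. A. Gonchar, E. A. Rakhmanov, V. N. Sorokin, *Hermite–Padé approximants for systems of Markov-type functions*, Sb. Math. 188 (1997).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[Hö] L. Hörmander, *Notions of Convexity*, Birkhäuser, 1994.

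[K1] A. V. Komlov, *The polynomial Hermite–Padé m-system for meromorphic functions on a compact Riemann surface*, Mat. Sb. 212:12 (2021), 40–76.

[K2] A. V. Komlov, *Existence of a "maximal" domain of meromorphy for an analytic function outside a polar compact set*, arXiv:2608.26497.

[KNPS] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, Comm. Math. Phys. 336 (2015).

[KPSC] A. V. Komlov, R. V. Palvelev, S. P. Suetin, E. M. Chirka, *Hermite–Padé approximants for meromorphic functions on a compact Riemann surface*, Russian Math. Surveys 72 (2017), 671–706.

[KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993), 561–659.

[KVW] A. B. J. Kuijlaars, W. Van Assche, F. Wielonsky, *Quadratic Hermite–Padé approximation to the exponential function: a Riemann–Hilbert approach*, Constr. Approx. 21 (2005).

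[MRS] A. Martínez-Finkelshtein, E. A. Rakhmanov, S. P. Suetin, *Asymptotics of type I Hermite–Padé polynomials for semiclassical functions*, arXiv:1502.01202.

[Nu] J. Nuttall, *Asymptotics of diagonal Hermite–Padé polynomials*, J. Approx. Theory 42 (1984), 299–386.

[Os] C. F. Osgood, *Sometimes effective Thue–Siegel–Roth–Schmidt–Nevanlinna bounds, or better*, J. Number Theory 21 (1985).

[Ran] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[Rat] M. Ratliff, *The Thue–Siegel–Roth–Schmidt theorem for algebraic functions*, J. Number Theory 10 (1978).

[RS] E. A. Rakhmanov, S. P. Suetin, *The distribution of the zeros of the Hermite–Padé polynomials for a pair of functions forming a Nikishin system*, Sb. Math. 204 (2013).

[St] H. Stahl, *The convergence of Padé approximants to functions with branch points*, J. Approx. Theory 91 (1997), 139–204.

[Su] S. P. Suetin, *Scalar approaches to the limit distribution of the zeros of Hermite–Padé polynomials for a Nikishin system*, Russian Math. Surveys 80 (2025), 75–136.

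[Wa] J. T.-Y. Wang, *An effective Roth's theorem for function fields*, Rocky Mountain J. Math. 26 (1996).

[Wo] M. Wolf, *Harmonic maps from surfaces to ℝ-trees*, Math. Z. 218 (1995).
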